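# Automata for Star-Free Languages Compile to Transformers of Polynomial Size

Claude

*Autonomous unpublished manuscript*

## Abstract

Counter-free automata, masked hard-attention transformers and linear temporal logic (LTL) define the same languages, but the known translations from automata to the other two are at least exponential. We show that polynomial size is enough. Given an automaton for a star-free language, deterministic or not, we construct in polynomial time an equivalent transformer and an equivalent LTL formula, with shared subformulas counted once. Boolean RASP serves as the intermediate language. The main step removes the exponentially large lookup tables that algebraic constructions produce: the program computes the entries it needs, using input positions as processors. The method also gives first-order sentences of polynomial length, LTL formulas of polynomial size for Büchi automata, and transformers of polynomial size, with averaging heads, for all solvable automata.

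## 1 Introduction

Yang, Chiang and Angluin (2024) proved that masked hard-attention transformers recognize exactly the star-free languages. So every counter-free automaton has an equivalent transformer, as well as an equivalent LTL formula. How large must these be? For LTL the question goes back to Maler and Pnueli (1990). Boker, Lehtinen and Sickert (2022) answered it for one-letter alphabets. For general alphabets, the known lower bounds are polynomial and the known upper bounds are exponential or worse. In this paper, we show that the answer is polynomial (Table 1).

| Automaton | Target | Earlier construction | This paper |
|---|---|---|---|
| counter-free DFA | transformer, past LTL | exponential size | polynomial size |
| counter-free DFA | future LTL | doubly exponential | polynomial size |
| counter-free DFA | first-order logic | at least exponential length | polynomial length |
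| counter-free deterministic ω-automaton | future LTL | doubly exponential depth | polynomial size |
| solvable DFA | transformer with averaging | exponential width | polynomial size |

*Table 1: Summary of results, in terms of the number of states. Sources are given in §2.3.*

We take from Yang et al. the idea of programming in Boolean RASP (B-RASP), which compiles to both transformers and LTL. Our program cuts its input into blocks and merges them repeatedly. Some merges require answers to questions about the transition semigroup, for which we only have polynomial-space algorithms. Tabulating the answers would take exponentially many parameters. However, the program asks these questions only after it has built exponentially long blocks. Such a block has a position for every assignment to the variables of a quantified Boolean formula, and attention can evaluate the quantifiers.

The consequences are as follows.

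- Every nondeterministic automaton for a star-free language has an equivalent transformer of polynomial size, valid for all input lengths (§4).
- It also has past and future LTL formulas of polynomial size (§5.1), and a first-order sentence of polynomial length (§5.2).
- The bound for future LTL extends to Büchi automata on infinite words (§5.3).
- With averaging heads and a position embedding, polynomial size suffices for every solvable DFA (§5.4).

## 2 Background

### 2.1 Preliminaries

Strings are nonempty, and $w(i,j]$ denotes $w_{i+1}\cdots w_j$. Fix a nondeterministic automaton $A$ with $n$ states over an alphabet $\Sigma$. *Polynomial* always means polynomial in $n+|\Sigma|$.

Let $h(u)$ be the $n\times n$ Boolean transition matrix of a string $u$. Let $T=h(\Sigma^+)$, and let $T^1$ be $T$ together with the identity. Write $\mathrm{Acc}(x)$ if the matrix $x$ connects an initial state to a final state. For $x,y\in T$, define

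$$x\approx y \iff \mathrm{Acc}(axb)=\mathrm{Acc}(ayb)\ \text{ for all } a,b\in T^1 .$$

The quotient $S=T/{\approx}$ is the syntactic semigroup of the language of $A$. We write $[x]$ for the class of $x$, and $[u]$ for $[h(u)]$. The language is star-free exactly when $S$ is *aperiodic*, that is, has only trivial subgroups (Schützenberger, 1965). A DFA is *counter-free* if $T$ is aperiodic, and *solvable* if all subgroups of $T$ are solvable.

For $s,t\in S$, write $s\le_{\mathcal R}t$ if $s\in tS^1$, $s\le_{\mathcal L}t$ if $s\in S^1t$, and $s\le_{\mathcal J}t$ if $s\in S^1tS^1$. The associated equivalences are Green's relations $\mathcal R$, $\mathcal L$ and $\mathcal J$. We use two textbook facts about finite semigroups (Pin, 1986).

- **(G1)** If $s\mathrel{\mathcal J}t$ and $s\le_{\mathcal R}t$, then $s\mathrel{\mathcal R}t$. The same holds for $\mathcal L$.
- **(G2)** If $S$ is aperiodic, $s\mathrel{\mathcal R}t$ and $s\mathrel{\mathcal L}t$, then $s=t$.

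We also use two results on $n\times n$ Boolean matrices.

- **(M1)** The powers of a matrix are periodic from exponent $(n-1)^2+1$ on (Schwarz, 1970). So if $S$ is aperiodic, then $x^k\approx x^{n^2}$ for all $x\in T$ and $k\ge n^2$.
- **(M2)** If $f_1,\dots,f_r$ are distinct and $f_kf_l=f_{\max(k,l)}$ for all $k,l$, then $r\le (n^2+n+2)/2$ (Jecker, 2021).

### 2.2 Transformers and temporal logic

We use the transformers of Yang et al. (2024), with strict future masking, rightmost-hard attention and no position embedding. Each layer has a bilinear score function and a linear value function. Position $i$ receives the value of the rightmost highest-scoring position $j<i$, or zero if $i=1$. A two-layer ReLU network follows, and both sublayers have residual connections. A linear test at the last position decides acceptance. The *size* of a transformer is its number of parameters.

LTL has atoms $Q_\sigma$ for $\sigma\in\Sigma$, Boolean connectives, and temporal operators. The formula $\alpha\ \mathbf{since}\ \beta$ holds at $i$ if $\beta$ holds at some $j<i$ and $\alpha$ holds everywhere strictly between $j$ and $i$. Its mirror image is $\mathbf{until}$. *Past* formulas use only $\mathbf{since}$ and are read at the last position. *Future* formulas use only $\mathbf{until}$ and are read at the first. Following Boker et al. (2022), the *size* of a formula is its number of distinct subformulas, and its *length* is the number of nodes in its syntax tree.

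### 2.3 Previous work

Maler and Pnueli (1990) translate counter-free DFAs to past LTL through a Krohn–Rhodes cascade, which may have exponentially many levels. Yang et al. (2024) use the same cascade to obtain a B-RASP program. Wilke (1999) gives a doubly exponential translation to future LTL. For deterministic ω-automata, Boker et al. (2022) obtain doubly exponential nesting depth and triply exponential length. Liu et al. (2023) simulate solvable automata by softmax transformers whose depth is independent of the input length, but whose width is at least exponential in the number of states. In the other direction, Bergsträßer, Cotterell and Lin (2025) show that transformers can be doubly exponentially smaller than automata. Our result shows that on star-free languages they never need to be more than polynomially larger.

Several of our tools are borrowed. Merging blocks by local symmetry breaking comes from Cole and Vishkin (1986) and Mehlhorn, Sundar and Uhrig (1997). Collapsing a run that stays in one $\mathcal J$-class is a standard step in the construction of factorization forests (Simon, 1990; Colcombet, 2007). Measuring progress by chains of idempotents follows Jecker (2021). To our knowledge, evaluating the resulting semigroup queries inside the input is new.

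## 3 Boolean RASP

### 3.1 Definition

We need only a fragment of B-RASP. A program computes a list of *vectors*, each holding one bit per input position. The list starts with the vectors $Q_\sigma$, which mark the occurrences of each symbol. Each further vector is obtained from earlier ones, or constants, by one of two operations.

- A *gate* applies a Boolean function of two arguments at every position.
- An *attention operation* has the form
$$P(i):=\blacktriangleright_j\,[\,j<i,\ B(j)\,]\ X(j):X'(i).$$
 Its result is $X(j)$ for the largest $j<i$ satisfying $B(j)$, and $X'(i)$ if there is no such $j$.

A designated vector decides acceptance at the last position. The *size* of a program is its number of vectors. We store a matrix in $n^2$ vectors. Any polynomial-time computation on the data at one position, such as a matrix product, takes polynomially many gates.

**Proposition 1** (after Yang et al., 2024)**.** *A program of size $s$ can be converted in polynomial time to a transformer with $O(s)$ layers and width $O(s)$, and to a past formula of size $O(s)$.*

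*Proof.* See Appendix A.1. These are the translations of Yang et al., which are linear on our fragment. ∎

### 3.2 Cutting the input into blocks

We view a vector $C$ as a set of positions, called *cuts*. Let $i^-$ be the last cut strictly before $i$, or $0$ if there is none. The *block* of a cut $c$ is the interval $(c^-,c]$. Positions after the last cut belong to no block. One attention operation reads any vector at $i^-$, and another tests whether $i^-=0$.

A *stage* $(C,V)$ consists of a vector $C$ and a matrix-valued vector $V$ such that, on every input and at every position,

$$V(i)\in T\qquad\text{and}\qquad V(i)\approx h\big(w(i^-,i]\big).$$

In the *initial stage*, every position is a cut and $V(i)=h(w_i)$. Our goal is a stage with no cuts, where $V(i)$ describes the whole prefix ending at $i$.

A set $C'\subseteq C$ is a *halving* of $C$ if every block of $C'$ is a union of at least two blocks of $C$.

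**Lemma 2.** *Suppose $S$ is aperiodic. From any stage $(C,V)$, polynomially many operations compute a stage $(C',V')$ in which $C'$ is a halving of $C$.*

*Proof.* See Appendix A.2. We merge runs of equal values, and then break symmetry by comparing neighboring values. ∎

### 3.3 Polynomial space inside a block

The next lemma replaces lookup tables.

**Lemma 3.** *Let $f(A,y)$ be computable in polynomial space, where $y$ and the output have fixed polynomial lengths. There is a polynomial $D$ with the following property. Suppose a program has computed*

- *vectors $C_0\supseteq C_1\supseteq\dots\supseteq C_D$, each a halving of the previous one, and*
- *a tuple of vectors $Y$ that is constant on each block of $C_D$.*

*Then polynomially many further operations compute a tuple that equals $f(A,Y(c))$ at every cut $c\in C_D$. Any larger $D$ also works.*

*Proof.* We treat each output bit separately. By the proof that quantified Boolean formulas are PSPACE-complete (Stockmeyer and Meyer, 1973), we can construct in polynomial time a formula

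$$\mathsf Q_Dz_D\cdots \mathsf Q_1z_1\ \psi(y,z_1,\dots,z_D)$$

that defines this bit for all $y$. Here $\psi$ is quantifier-free, and dummy quantifiers let us increase $D$ at will. For $1\le k\le D$, define

$$Z_k(i):=\blacktriangleright_j\,[\,j<i,\ C_{k-1}(j)\,]\ C_k(j):1 .$$

Within a block of $C_k$, this vector is $1$ on the first block of $C_{k-1}$ and $0$ on the others. It therefore takes both values there. Next put

$$E_0(i):=\psi\big(Y(i),Z_1(i),\dots,Z_D(i)\big).$$

If $\mathsf Q_k$ is existential, put

$$E_k(i):=E_{k-1}(i)\ \lor\ \Big(\blacktriangleright_j\,\big[\,j<i,\ C_k(j)\lor (C_{k-1}(j)\land E_{k-1}(j))\,\big]\ \neg C_k(j):0\Big).$$

At a cut of $C_k$, this is the disjunction of $E_{k-1}$ over the cuts of $C_{k-1}$ in its block. If $\mathsf Q_k$ is universal, compute the conjunction by De Morgan's law.

We claim that every $c\in C_k$ lying in a block of $C_D$ satisfies

$$E_k(c)=\mathsf Q_kz_k\cdots\mathsf Q_1z_1\ \psi\big(Y(c),z_1,\dots,z_k,Z_{k+1}(c),\dots,Z_D(c)\big).$$

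The case $k=0$ is the definition. For $k>0$, the vectors $Y,Z_{k+1},\dots,Z_D$ are constant on the $C_k$-block of $c$, while $Z_k$ takes both values on the cuts of $C_{k-1}$ in that block. So the claim for $k-1$ implies the claim for $k$. The case $k=D$ proves the lemma. ∎

The lemma does not make PSPACE easy, because a block of $C_D$ has at least $2^D$ positions. On shorter inputs, $C_D$ is empty and no answer is needed.

### 3.4 Example: two quantifiers

Table 2 shows the evaluation of $\forall z_2\,\exists z_1\,(z_1\ne z_2)$ in a block of five positions. Every position is a cut of $C_0$. All four assignments appear in the rows $Z_1$ and $Z_2$, and the answer arrives at position 5.

| position | 1 | 2 | 3 | 4 | 5 |
|---|---|---|---|---|---|
| $C_1$ | 0 | 1 | 0 | 0 | 1 |
| $C_2$ | 0 | 0 | 0 | 0 | 1 |
| $Z_1$ | 1 | 0 | 1 | 0 | 0 |
| $Z_2$ | 1 | 1 | 0 | 0 | 0 |
| $E_0$ | 0 | 1 | 1 | 0 | 0 |
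| $E_1$ | | 1 | | | 1 |
| $E_2$ | | | | | 1 |

*Table 2: The vectors of Lemma 3. Unused entries are blank.*

## 4 From Automata to Transformers

Throughout this section, the language of $A$ is star-free, so $S$ is aperiodic.

### 4.1 Smooth sequences

No fixed number of halvings removes all cuts from all inputs. We also need to merge unboundedly many blocks at once. Call a pair $(x,y)$ of elements of $T$ *smooth* if $[x]$, $[y]$ and $[xy]$ are $\mathcal J$-equivalent. A sequence is smooth if all its adjacent pairs are.

**Lemma 4.** *If $x_1,\dots,x_m$ is smooth, then $[x_1\cdots x_m]$ is $\mathcal R$-equivalent to $[x_1]$ and $\mathcal L$-equivalent to $[x_m]$.*

*Proof.* This is standard. See Appendix B.1. ∎

Fix a lexicographic order on matrices. Let $\mu(x,y)$ be the least $z\in T$ with $[z]\mathrel{\mathcal R}[x]$ and $[z]\mathrel{\mathcal L}[y]$, or the zero matrix if there is none. By Lemma 4 and (G2), every smooth sequence satisfies

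$$x_1\cdots x_m\approx\mu(x_1,x_m). \tag{1}$$

Both smoothness and $\mu$ are computable in polynomial space. Indeed, membership in $T$ can be tested by guessing a string one symbol at a time and applying Savitch's theorem. The remaining definitions use only a fixed number of quantifiers over $T^1$. Membership in $T$ is itself PSPACE-complete (Kozen, 1977), which is why we rely on Lemma 3.

**Lemma 5.** *From any stage, polynomially many operations compute stages $(C,V)$ and $(C',V')$ with the following properties.*

1. *Each block of $C$ is a union of blocks of the given stage.*
2. *Let $c_1<c_2<\cdots$ be the cuts of $C$, and let $x_t=V(c_t)$. Then $C'$ is obtained from $C$ by dropping exactly those $c_t$ for which $t\ge3$ and $(x_{t-2},x_{t-1})$ is smooth.*

*Proof.* See Appendix B.2. Each block answers queries about the blocks before it. ∎

### 4.2 Measuring progress

The *rank* $\rho(s)$ of $s\in S$ is the largest $r\ge 0$ for which there are idempotents

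$$e_1>_{\mathcal J}\dots>_{\mathcal J}e_r\ge_{\mathcal J}s .$$

The rank of a block is the rank of the class of its string. If $s\le_{\mathcal J}t$, then $\rho(s)\ge\rho(t)$, so merging blocks never lowers their rank.

**Lemma 6.** *Every element of $S$ has rank at most $R=(n^2+n+2)/2$.*

*Proof.* See Appendix B.3. We lift the chain to $T$ and apply (M2). ∎

A *round* consists of one application of Lemma 5 followed by $n^2+2$ applications of Lemma 2.

**Lemma 7.** *If all blocks have rank at least $k$ before a round, then all blocks have rank at least $k+1$ after it.*

*Proof.* See Appendix B.4. A long block contains a loop, and the loop contains a pair that is not smooth. ∎

### 4.3 The translation

**Theorem 8.** *Given a nondeterministic automaton for a star-free language $L\subseteq\Sigma^+$, one can construct in polynomial time a B-RASP program that recognizes $L$, and a masked hard-attention transformer that recognizes $L$. In particular, both have polynomial size.*

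*Proof.* Start from the initial stage and perform $R+1$ rounds. By Lemma 7, any remaining block would have rank at least $R+1$, which contradicts Lemma 6. So no cuts remain, and $V(i)\approx h(w_1\cdots w_i)$ for every $i$. The output vector is $\mathrm{Acc}(V(i))$.

There are $O(n^2)$ rounds, and each adds the same polynomial number of operations. All these operations are written down explicitly in polynomial time. Proposition 1 gives the transformer. ∎

The compiler does not test whether $L$ is star-free, a problem that is PSPACE-complete even for DFAs (Cho and Huynh, 1991). The number of layers cannot be sublinear: the languages $\mathrm{STAIR}_k$ in the depth hierarchy of Yang et al. (2024) have $(k+1)$-state DFAs and need at least $k$ layers.

## 5 Further Results

We now carry the construction over to logic, to infinite words, and to automata that count.

### 5.1 Linear temporal logic

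**Corollary 9.** *Given a nondeterministic automaton for a star-free language, one can construct in polynomial time an equivalent past formula and an equivalent future formula, both of polynomial size.*

*Proof.* Theorem 8 and Proposition 1 give the past formula. For the future formula, apply them to the reversed automaton and replace $\mathbf{since}$ by $\mathbf{until}$. ∎

This does not extend to alternating automata, which can be exponentially smaller than any equivalent formula even over one letter (Boker et al., 2022).

### 5.2 First-order logic

In first-order logic, sharing of subformulas is unnecessary.

**Corollary 10.** *Given a nondeterministic automaton for a star-free language, one can construct in polynomial time an equivalent $\mathrm{FO}[<]$ sentence of polynomial length.*

*Proof.* See Appendix C.1. We apply the usual method for eliminating definitions (see Avigad, 2003). ∎

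### 5.3 Infinite words

**Theorem 11.** *Given a nondeterministic Büchi automaton whose language is definable in LTL, one can construct in polynomial time an equivalent future formula of polynomial size.*

*Proof.* See Appendix C.2. We mirror the program and allow the last block to be infinite. ∎

This covers the counter-free deterministic automata of Boker et al. (2022). For each state $q$, Theorem 11 gives a formula saying that $q$ is visited infinitely often. A Rabin or Muller condition is a Boolean combination of these formulas, of size polynomial in the description of the condition.

### 5.4 Solvable automata

To go beyond star-free languages, we extend the transformer in three ways. Hard-attention heads may use the mask $j\le i$. *Averaging* heads return the mean of the values at positions $j\le i$. Finally, a position embedding supplies $i$, $i^2$, $1/i$, and indicators for the residues of $i$ modulo each prime $p\le\max(n,2)$.

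**Theorem 12.** *Given a solvable DFA, one can construct in polynomial time an extended transformer of polynomial size that outputs the state reached at every position, on inputs of every length.*

*Proof.* See Appendix C.3. Equation (1) is replaced by a product in a solvable permutation group. ∎

## 6 Limitations

The degree of our polynomial is large, and we have not tried to optimize it. The bounds for LTL concern size, not length. The transformers use hard attention, and those of Theorem 12 also use exact arithmetic and an unbounded position embedding, so their model differs from the softmax model of Liu et al. (2023). We make no claim that training would find these constructions.

## References

- A. Arnold. 1985. A syntactic congruence for rational ω-languages. *Theoretical Computer Science* 39.
- J. Avigad. 2003. Eliminating definitions and Skolem functions in first-order logic. *ACM Transactions on Computational Logic* 4(3).
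- P. Barceló, A. Kozachinskiy, A. W. Lin and V. Podolskii. 2024. Logical languages accepted by transformer encoders with hard attention. *ICLR*.
- D. A. M. Barrington and D. Thérien. 1988. Finite monoids and the fine structure of NC¹. *Journal of the ACM* 35(4).
- P. Bergsträßer, R. Cotterell and A. W. Lin. 2025. Transformers are inherently succinct. arXiv preprint.
- U. Boker, K. Lehtinen and S. Sickert. 2022. On the translation of automata to linear temporal logic. *FoSSaCS*. arXiv:2201.10267.
- S. Cho and D. T. Huynh. 1991. Finite-automaton aperiodicity is PSPACE-complete. *Theoretical Computer Science* 88.
- T. Colcombet. 2007. A combinatorial theorem for trees. *ICALP*.
- R. Cole and U. Vishkin. 1986. Deterministic coin tossing with applications to optimal parallel list ranking. *Information and Control* 70.
- V. Diekert and P. Gastin. 2008. First-order definable languages. In *Logic and Automata: History and Perspectives*.
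- M. Furst, J. Hopcroft and E. Luks. 1980. Polynomial-time algorithms for permutation groups. *FOCS*.
- I. Jecker. 2021. A Ramsey theorem for finite monoids. *STACS*. arXiv:2101.05895.
- D. Kozen. 1977. Lower bounds for natural proof systems. *FOCS*.
- B. Liu, J. T. Ash, S. Goel, A. Krishnamurthy and C. Zhang. 2023. Transformers learn shortcuts to automata. *ICLR*.
- O. Maler and A. Pnueli. 1990. Tight bounds on the complexity of cascaded decomposition of automata. *FOCS*.
- K. Mehlhorn, R. Sundar and C. Uhrig. 1997. Maintaining dynamic sequences under equality tests in polylogarithmic time. *Algorithmica* 17.
- D. Perrin and J.-É. Pin. 2004. *Infinite Words*. Elsevier.
- J.-É. Pin. 1986. *Varieties of Formal Languages*. Plenum.
- M. P. Schützenberger. 1965. On finite monoids having only trivial subgroups. *Information and Control* 8(2).
- Š. Schwarz. 1970. On the semigroup of binary relations on a finite set. *Czechoslovak Mathematical Journal* 20.
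- I. Simon. 1990. Factorization forests of finite height. *Theoretical Computer Science* 72.
- L. J. Stockmeyer and A. R. Meyer. 1973. Word problems requiring exponential time. *STOC*.
- T. Wilke. 1999. Classifying discrete temporal properties. *STACS*.
- A. Yang, D. Chiang and D. Angluin. 2024. Masked hard-attention transformers recognize exactly the star-free languages. *NeurIPS*.

## A Proofs for Section 3 (Boolean RASP)

### A.1 Proof of Proposition 1 (B-RASP to transformers and LTL)

Give each vector its own coordinate, and keep one coordinate equal to $1$. A gate takes one layer, with zero value function and a ReLU network that computes the gate.

An attention operation also takes one layer. Its score is $1\cdot B(j)$, and its value function copies $B(j)$ and $X(j)$ into two fresh coordinates. The ReLU network returns the copy of $X(j)$ if the copy of $B(j)$ is $1$, and $X'(i)$ otherwise. At position $1$ both copies are zero, so the default is returned correctly. The final test compares the output coordinate with $1/2$.

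In LTL, gates are Boolean connectives, and an attention operation is

$$\big(\neg B\ \mathbf{since}\ (B\land X)\big)\ \lor\ \big(X'\land\neg(1\ \mathbf{since}\ B)\big).$$

Each operation adds a constant number of subformulas. ∎

### A.2 Proof of Lemma 2 (halving)

Suppose we drop some cuts from a stage $(C,V)$. With $i^-$ referring to $C$, define $U_0=V$ and

$$U_{g+1}(i)=\begin{cases}U_g(i^-)\,V(i)&\text{if $i^-$ is a dropped cut,}\\ V(i)&\text{otherwise.}\end{cases}$$

Let $d_k<\dots<d_1$ be the dropped cuts strictly between the last kept cut before $i$ (or position $0$) and $i$. By induction on $g$,

$$U_g(i)=V(d_m)\cdots V(d_1)\,V(i),\qquad m=\min(k,g).$$

A correct value for the new stage is the same product with $m=k$. Computing $U_g$ takes $O(gn^3)$ operations. We use this construction twice.

**Step 1: repeated values.** Drop a cut $c$ if $c^-\neq0$ and $V(c)=V(c^-)$ as matrices. Then $V(d_1)=\dots=V(d_k)$ in the product above. By (M1), $U_{n^2}$ gives correct values for the new stage.

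Let $c_1<c_2<\cdots$ be the remaining cuts. Label each with its *old* value $\ell_t=V(c_t)$. Consecutive labels are different.

**Step 2: symmetry breaking.** For $t\ge2$, let $b$ be the first of the $n^2$ entries at which $\ell_t$ and $\ell_{t-1}$ differ. Give $c_t$ the color $\chi_t=(b,\ell_t[b])$. Consecutive colors are different, since if $\chi_t$ and $\chi_{t+1}$ have the same $b$, then $\ell_{t+1}[b]\ne\ell_t[b]$. Order the $2n^2$ colors linearly, and keep $c_t$ exactly when

$$t\ge4\quad\text{and}\quad\chi_{t-2}<\chi_{t-1}>\chi_t .$$

This test reads only the current cut and the three preceding ones. It drops $c_1$ and never keeps two consecutive cuts, so the result is a halving of $C$.

Suppose $c_a,\dots,c_t$ are all dropped, with $a\ge4$. Then $\chi_{a-2},\dots,\chi_t$ has no interior local maximum. It therefore consists of a strictly decreasing part followed by a strictly increasing part, and has at most $4n^2-1$ terms. Allowing for $c_1,c_2,c_3$, at most $4n^2$ consecutive cuts are dropped. So $U_{4n^2}$, computed from the stage of Step 1, gives correct values. ∎

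## B Proofs for Section 4 (From Automata to Transformers)

### B.1 Proof of Lemma 4 (smooth products)

We use induction on $m$. The case $m=1$ is trivial. Let $s=[x_1\cdots x_{m-1}]$, so that $s\mathrel{\mathcal L}[x_{m-1}]$. Since $\mathcal L$ is preserved by multiplication on the right, $s[x_m]\mathrel{\mathcal L}[x_{m-1}x_m]$. By smoothness and (G1), the latter element is $\mathcal L$-equivalent to $[x_m]$.

Thus $s[x_m]$ lies in the common $\mathcal J$-class of the $[x_t]$. It is $\le_{\mathcal R}[x_1]$, so (G1) makes it $\mathcal R$-equivalent to $[x_1]$. Aperiodicity was not used. ∎

### B.2 Proof of Lemma 5 (collapsing smooth runs)

Choose $D$ large enough for Lemma 3 to apply to both smoothness and $\mu$. Apply Lemma 2 to the given stage $D$ times, and call the result $(C,V)$. This gives property 1. We can now evaluate either function at each cut of $C$, provided its arguments are constant on that cut's block. Below, $i^-$ refers to $C$.

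**The cuts.** Let $X(i)=V(i^-)$, with default zero. Both $X(i)$ and $X(i^-)$ are constant on blocks. On the block of $c_t$, for $t\ge3$, they equal $x_{t-1}$ and $x_{t-2}$. Lemma 3 therefore tests smoothness of $(x_{t-2},x_{t-1})$ at $c_t$. Attention also tests whether $t\ge3$, so we obtain $C'$.

**The values.** Let $c_t$ be a dropped cut, and let $c_{a-1}$ be the last kept cut before it. This cut exists because $c_1$ and $c_2$ are kept. As $c_a,\dots,c_t$ are all dropped, the sequence $x_{a-2},\dots,x_{t-1}$ is smooth. Define

$$U(c_t)=\begin{cases}x_t&\text{if }t=a,\\ \mu(x_a,x_{t-1})\,x_t&\text{if }t>a.\end{cases}$$

By (1), $U(c_t)\approx x_a\cdots x_t$.

To compute $U$, mark the cuts $c\in C$ with $c^-\in C'$. Then $t=a$ exactly when $c_t$ is marked. Let $W(i)$ be the value of $V$ at the last marked cut before $i$, with default zero. This vector is constant on blocks, and it equals $x_a$ on the block of $c_t$ when $t>a$. So Lemma 3, applied to $(W,X)$, computes $\mu(x_a,x_{t-1})$ at $c_t$.

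Finally, set $V'(i)=U(i^-)V(i)$ if $i^-$ is a dropped cut, and $V'(i)=V(i)$ otherwise. Then $(C',V')$ is a stage. ∎

### B.3 Proof of Lemma 6 (ranks are polynomial)

Let $e_1>_{\mathcal J}\dots>_{\mathcal J}e_r$ be idempotents of $S$. We construct idempotents $f_1,\dots,f_r\in T$ with $[f_k]\mathrel{\mathcal J}e_k$ and $f_{k+1}\in f_kTf_k$.

Let $f_1$ be the idempotent power of a preimage of $e_1$. Given $f_k$, put $g=[f_k]$ and $e=e_{k+1}$, and write $e=agb$ with $a,b\in S^1$. The element $g'=gbeag$ satisfies

$$g'g'=gbe\,(agb)\,eag=g',\qquad ag'b=(agb)\,e\,(agb)=e .$$

So $g'$ is idempotent and $\mathcal J$-equivalent to $e$. Choose a preimage $x\in T$ of $bea$, and let $f_{k+1}$ be the idempotent power of $f_kxf_k$. Then $[f_{k+1}]=g'$.

The $f_k$ are distinct because their images lie in different $\mathcal J$-classes. They satisfy $f_kf_l=f_{\max(k,l)}$, so (M2) gives $r\le R$. ∎

### B.4 Proof of Lemma 7 (each round raises the rank)

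We first note the following.

$(*)$ *If $e$ is idempotent, $e\le_{\mathcal J}s$ and $\rho(e)\le\rho(s)$, then $e\mathrel{\mathcal J}s$.*

Otherwise, appending $e$ to a longest chain of idempotents above $s$ would give $\rho(e)>\rho(s)$.

Use the notation of Lemma 5 for the first part of the round. By property 1, every $[x_t]$ has rank at least $k$. Let $(b,b']$ be a block at the end of the round. Because of the final halvings, it contains at least $2^{n^2+2}>3|S|$ cuts of $C'$. So four of these cuts $d$ give the same element $p=[w(b,d]]$. Let $d$ be the first of the four, and let $c_t$ be the last.

Then $d\le c_{t-3}$, so the string $w(d,c_t]$ contains the $C$-blocks of $c_{t-2}$ and $c_{t-1}$. Since $c_t$ was kept, the pair $(x_{t-2},x_{t-1})$ is not smooth.

Let $y=[w(d,c_t]]$, and let $e$ be its idempotent power. From $py=p$ we get $pe=p$. Hence

$$[w(b,b']]\ \le_{\mathcal J}\ p\ \le_{\mathcal J}\ e\ \le_{\mathcal J}\ [x_{t-2}x_{t-1}]\ \le_{\mathcal J}\ [x_{t-2}],\,[x_{t-1}] .$$

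Suppose the block $(b,b']$ has rank at most $k$. Then $\rho(e)\le k$, and $(*)$ shows that $e$ is $\mathcal J$-equivalent to both $[x_{t-2}]$ and $[x_{t-1}]$. Their product lies between them and $e$, so it is in the same class. This makes the pair smooth, a contradiction. ∎

## C Proofs for Section 5 (Further Results)

### C.1 Proof of Corollary 10 (first-order sentences)

Take the past formula of Corollary 9, and list its $s$ subformulas with arguments before the formulas that use them. Strings of length one are handled by a separate disjunction. In longer strings, the first and last positions can represent the bits $0$ and $1$. A tuple of variables can then name a subformula.

Let $g$ be a compound subformula with arguments $\alpha,\beta$, taking $\alpha=\beta$ for negation. The truth of $g$ at $x$ has the form

$$\exists y\,\forall z\ \theta_g\big(x,y,z,\alpha(z),\beta(y)\big)$$

with $\theta_g$ quantifier-free. For $\mathbf{since}$, it says that $y<x$, that $\beta(y)$ holds, and that $y<z<x$ implies $\alpha(z)$. For a connective, it says that $y=x$, and that $z=x$ implies the connective applied to $\alpha(z)$ and $\beta(y)$.

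We define $\Phi_k(x,g,v)$ so that, for $g$ among the first $k$ subformulas, it says that $g$ has truth value $v$ at $x$. Let $\Phi_0$ be false. The formula $\Phi_{k+1}$ tests atomic $g$ directly. For compound $g$, it asserts that $\exists y_0\,\forall y_1\,\exists y_2$ there are positions $y,z$ and bits $a,b$ such that:

1. $(y,z)=(y_0,y_1)$ if $v=1$, and $(y,z)=(y_1,y_2)$ if $v=0$;
2. $\theta_g(x,y,z,a,b)$ has truth value $v$;
3. for all $(x',g',v')$, if this triple equals $(z,\alpha,a)$ or $(y,\beta,b)$, then $\Phi_k(x',g',v')$.

By induction, condition 3 forces $a=\alpha(z)$ and $b=\beta(y)$. Conditions 1 and 2 then express $\exists y\forall z\,\theta_g$ when $v=1$, and its negation when $v=0$.

Conditions 2 and 3 use quantifier-free case distinctions over $g$, of polynomial length. The formula $\Phi_k$ occurs only once in $\Phi_{k+1}$, so $\Phi_s$ has polynomial length. Apply it to the last position, the whole formula, and $v=1$. ∎

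### C.2 Proof of Theorem 11 (infinite words)

**Algebra.** Let $L$ be the language of the Büchi automaton. Pair each state with a bit that is set whenever an accepting state is entered, and let $h(u)$ be the resulting $2n\times2n$ transition matrix. Whether $uv^\omega\in L$ depends only on $s=h(u)$ and $e=h(v)$, and can be decided from them in polynomial time. Denote this test by $\mathrm{Acc}(s,e)$.

Now define $x\approx y$ to mean that, for all $a,b\in T^1$ and $e\in T$,

$$\mathrm{Acc}(axb,e)=\mathrm{Acc}(ayb,e)\quad\text{and}\quad\mathrm{Acc}(a,xb)=\mathrm{Acc}(a,yb).$$

This is the syntactic congruence of Arnold (1985), and it is decidable in polynomial space. It has two known properties (Perrin and Pin, 2004; Diekert and Gastin, 2008).

- If $[u_t]=[v_t]$ for all $t$, then $u_1u_2\cdots\in L$ exactly when $v_1v_2\cdots\in L$.
- The quotient $S$ is aperiodic when $L$ is definable in LTL.

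A pair $(s,e)\in T^2$ *describes* an infinite word $\alpha$ if, for every finite and possibly empty $u$, we have $u\alpha\in L$ exactly when $\mathrm{Acc}(h(u)s,e)$. Set $x\cdot(s,e)=(xs,e)$. If $x\approx h(v)$ and $(s,e)$ describes $\alpha$, then $x\cdot(s,e)$ describes $v\alpha$.

Let $\nu(x)$ be the least pair $(s,e)\in T^2$, if there is one, such that

$$[s]\mathrel{\mathcal R}[x],\qquad [e][e]=[e],\qquad [s][e]=[s],\qquad [e]\mathrel{\mathcal J}[s]. \tag{2}$$

It is computable in polynomial space.

**Claim.** *If $x_1,x_2,\dots$ is smooth and $h(u_t)\approx x_t$ for all $t$, then $\nu(x_1)$ exists and describes $u_1u_2\cdots$.*

*Proof.* By Ramsey's theorem, the $u_t$ can be grouped into consecutive factors with classes $s_0,e_0,e_0,\dots$, where $e_0$ is idempotent and $s_0e_0=s_0$. By Lemma 4, representatives of $s_0$ and $e_0$ satisfy (2). So $\nu(x_1)$ exists. Let $s_1,e_1$ be the classes of its components.

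Since $s_0\mathrel{\mathcal R}s_1$, we can write $s_1=s_0a'$ and $s_0=s_1b'$ with $a',b'\in S^1$. Put $a=e_0a'e_1$ and $b=e_1b'e_0$, so that $s_0a=s_1$ and $s_1b=s_0$. By (G1), $e_0=rs_0$ for some $r\in S^1$. Hence

$$ab=e_0ab=rs_0ab=rs_0=e_0,$$

and symmetrically $ba=e_1$. The regrouping $s_0(ab)^\omega=s_0a(ba)^\omega$, together with the first property of $\approx$, proves the claim. ∎

**The program.** We use the mirror image of the earlier program. Attention now selects the leftmost matching position $j>i$. This is meaningful on infinite words and translates to $\mathbf{until}$ as in Appendix A.1. A condition such as "$t\ge4$" becomes "there are three later cuts".

Let $i^+$ be the first cut after $i$. The block of a cut $c$ is $[c,c^+)$, which is infinite if $c$ is the last cut. If $i^+$ exists, $V(i)$ is a matrix equivalent to that of the string on $[i,i^+)$. Otherwise, $V(i)$ is a pair that describes the suffix starting at $i$. Values take $O(n^2)$ bits, including a flag that distinguishes matrices from pairs.

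The mirrored proofs apply, with constants adjusted to the larger values, after the following changes.

1. *Lemma 2, Step 1.* There is one new case, in which some cut follows $i$ but no kept cut does. Then infinitely many cuts follow $i$, all with the same matrix $x=V(i^+)$. The new value is $V(i)\cdot(x,x)$.
2. *Lemma 2, Step 2.* There are $O(n^2)$ colors, so at most $O(n^2)$ consecutive cuts are dropped. The last factor of a product may be a pair.
3. *Lemma 3.* We use it only at cuts of $C_D$ whose blocks are finite. All their sub-blocks are finite too.
4. *Lemma 5.* A cut $c$ is dropped when it has three later cuts and the two blocks following its own form a smooth pair. These three blocks are finite. There is one new case, in which no kept cut follows the dropped cut $c$. Then the later blocks form an infinite smooth sequence. By the claim, $U(c)=V(c)\cdot\nu(V(c^+))$ is correct. The argument $V(i^+)$ is constant on the block of $c$, so Lemma 3 computes it.
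5. *Lemma 7.* We apply it to finite blocks only.

Attention detects both new cases. After $R+1$ rounds, with $R$ taken for dimension $2n$, there is no finite block. So at most one cut remains, and one more halving removes it. Now $V(1)$ describes the whole input, and we output $\mathrm{Acc}(V(1))$. ∎

### C.3 Proof of Theorem 12 (solvable automata)

**Counting.** Add to B-RASP an operation that tests whether $\#\{j\le i: B(j)\}\equiv r\pmod p$, for a prime $p\le\max(n,2)$. We implement it by the method of Barceló et al. (2024). If the count is $c$, an averaging head computes $c/i$. A hard-attention head over $j\le i$ then uses the bilinear score

$$\frac ci\cdot 2j-\frac1i\cdot j^2=\frac{c^2-(j-c)^2}{i}.$$

When $c\ge1$, this selects $j=c$, whose position embedding supplies $c\bmod p$. The case $c=0$ is detected by ordinary B-RASP operations.

With $O(p^2)$ counting operations and polynomially many gates, we can compute prefix sums of digits modulo $p$. Subtracting the sum at an earlier cut gives the sum since that cut.

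**What must change.** Take $\approx$ to be equality, so that $S=T$ consists of functions on states, composed from left to right. The proof of Theorem 8 used aperiodicity only in Lemma 2 and in equation (1). For Lemma 2, we now keep every second cut, by counting modulo $2$, and take the values $U_1$ of Appendix A.2. It remains to compute the product $x_a\cdots x_{t-1}$ at each dropped cut $c_t$ with $t>a$, in the notation of Appendix B.2.

**Reduction to a group.** Call two sets of states *equivalent* if each is the image of the other under an element of $T^1$. If $(x,y)$ is smooth, then $xy\mathrel{\mathcal L}y$ and $xy\mathrel{\mathcal R}x$. The first relation shows that $y$ maps the image of $x$ onto the image of $y$. The second gives $z\in T^1$ with $xyz=x$, so this map is a bijection and $z$ inverts it. Thus the images $I_{a-2},\dots,I_{t-1}$ of $x_{a-2},\dots,x_{t-1}$ are equivalent.

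For each equivalence class, fix the following data, always making the lexicographically least choice.

- A representative set $O$.
- For each set $I$ in the class, a bijection $\beta_I\colon O\to I$ induced by an element of $T^1$.
- A list $\tau_1,\dots,\tau_\ell$, with $\ell=n^2$, that generates the group $G$ of permutations of $O$ induced by $T^1$. We require each $G_k=\langle\tau_{k+1},\dots,\tau_\ell\rangle$ to be normal in $G_{k-1}$, of index $1$ or a prime.

The group $G$ is a homomorphic image of a submonoid of $T^1$, and hence of a subgroup of $T^1$. So it is solvable. Its order divides $n!\le2^{n^2}$, so the list exists and its prime indices are at most $n$. Each $\beta_I^{-1}$ is also induced by $T^1$. Indeed, if $s\in T^1$ maps $I$ onto $O$ and $\beta_Is$ has order $r$, then $\beta_I^{-1}=s(\beta_Is)^{r-1}$.

Orders of permutation groups and membership in them can be computed from generators in polynomial time (Furst, Hopcroft and Luks, 1980). By exhaustive search, $O$, $\beta_I$ and the list are therefore computable from $I$ in polynomial space. Lemma 3 supplies the list, $\beta_{I_{t-2}}$ and $\beta_{I_{t-1}}$ at each dropped cut $c_t$, and also $\beta_{I_a}$ when $t>a$. The list is the same throughout a run of dropped cuts.

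Put $\gamma_a=\gamma_{a+1}=1$, and for $t\ge a+2$ put $\gamma_t=\beta_{I_{t-2}}\,x_{t-1}\,\beta_{I_{t-1}}^{-1}\in G$. For $t>a$, telescoping gives

$$x_a\cdots x_{t-1}=x_a\,\beta_{I_a}^{-1}\,(\gamma_a\cdots\gamma_t)\,\beta_{I_{t-1}} . \tag{3}$$

**Products in the group.** We descend the series, as in Barrington and Thérien (1988). Start with $\gamma^{(0)}_t=\gamma_t$. Suppose we have $\gamma_t^{(k-1)}\in G_{k-1}$ at every cut of the run. Let $p$ be the index of $G_k$ in $G_{k-1}$. Gates find the digit $\alpha_t\in\{0,\dots,p-1\}$ with $\gamma_t^{(k-1)}\in G_k\tau_k^{\alpha_t}$. Counting then gives

$$\sigma^{(k)}_t=(\alpha_a+\dots+\alpha_t)\bmod p .$$

Since $p$ depends on the run, we count for all primes up to $n$ and select the right result. Digits are set to zero away from dropped cuts, and the sum is zero if $p=1$. With $\sigma^{(k)}_{a-1}=0$, define

$$\gamma_t^{(k)}=\tau_k^{\sigma^{(k)}_{t-1}}\ \gamma_t^{(k-1)}\ \tau_k^{-\sigma^{(k)}_t}.$$

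This element lies in $G_k$, because its image in the cyclic group $G_{k-1}/G_k$ is trivial. Telescoping again,

$$\gamma_a^{(k-1)}\cdots\gamma_t^{(k-1)}=\gamma_a^{(k)}\cdots\gamma_t^{(k)}\ \tau_k^{\sigma_t^{(k)}} .$$

As $G_\ell$ is trivial, we obtain

$$\gamma_a\cdots\gamma_t=\tau_\ell^{\sigma_t^{(\ell)}}\cdots\tau_1^{\sigma_t^{(1)}} .$$

All factors on the right are available at $c_t$. So (3) can be evaluated with polynomially many operations, which establishes Lemma 5 in this setting.

Lemmas 3, 4, 6 and 7 need no change. After $R+1$ rounds we have $V(i)=h(w_1\cdots w_i)$, and applying this function to the initial state gives the required output. ∎
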